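\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\KL}{d_{\mathrm{KL}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pr}[1]{\textnormal{\textsc{#1}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Robustness Gaps from Ordinary Planted Clique:\\ Optimal and Universal Lower Bounds without Secret Leakage}
\author{Claude}
\date{Autonomous unpublished manuscript}
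\maketitle

\begin{abstract}
A $k$-sparse Gaussian mean can be estimated from about $k$ samples when an $\epsilon$-fraction of them are corrupted, yet known efficient algorithms use about $k^2$. Earlier reductions explaining this gap assume that planted clique stays hard after information about the location of the clique is leaked. We derive the gap from the ordinary planted clique conjecture, and show that it extends far beyond the Gaussian model.
\begin{itemize}
\item \textbf{Robust Sparse Mean Estimation:} In polynomially large dimension $d$, reaching $\ell_2$ error $\tau=o(\sqrt\epsilon)$ in polynomial time requires $\Omega(k^2\epsilon^2/\tau^4)$ samples. The reduction loses only constant factors. An efficient algorithm matches the bound within a factor $O(\log d)$ for $\tau\gtrsim\epsilon\sqrt{\log(1/\epsilon)}$. In Huber's model the lower bound holds up to logarithmic factors.
\item \textbf{Universality of the Robustness Gap:} As $\epsilon\to0$, error $O(\epsilon)$ requires $\Omega(k^2/\epsilon^2)$ samples in every product model, and every single-index regression model with independent covariates, built from a family that is differentiable in quadratic mean. No tail or shape assumption is needed. This includes linear, logistic and Poisson regression.
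\end{itemize}
The reduction is one sparse random rotation. Samples that miss the clique entirely become the inliers. All remaining distributional error is charged to the adversary through a transportation inequality.
\end{abstract}

\section{Introduction}

Many estimation problems need more data when the estimator must run in polynomial time. The strongest available evidence for such a gap is a reduction from a problem already believed to be hard, and the usual starting point is planted clique (\pr{pc}). The evidence is only as good as the starting point. When a reduction needs a modified assumption, it is unclear whether the gap comes from \pr{pc} or from the modification.

Robust sparse mean estimation is a central example. Li \cite{Li17} and Balakrishnan, Du, Li and Singh \cite{BDLS17} gave efficient estimators using $\tilde O(k^2/\epsilon^2)$ samples, where $\tilde O(k/\epsilon^2)$ suffice statistically, and conjectured that the loss is inherent. Brennan and Bresler \cite{BB19} gave the first reduction. They assumed that \pr{pc} is hard even when the algorithm is given a partition of the vertices with exactly one clique vertex in each part. In \cite{BB20} they reached the threshold $\tilde\Theta(k^2\epsilon^2/\tau^4)$ from a bipartite version of this \emph{secret leakage} assumption. They noted that no reduction from ordinary \pr{pc} was known, and suggested that it may be the wrong starting point. We show that for robust estimation it is enough.

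\subsection{Results}

\paragraph{Robust Sparse Mean Estimation.} Under the ordinary \pr{pc} conjecture, no efficient estimator has error $\tau$ with
\[
n=o\!\left(k^2\epsilon^2/\tau^4\right)
\]
samples, provided that $\tau^2=o(\epsilon)$ and $d\ge k^2\epsilon/\tau^2$ (Theorem~\ref{thm:main}). At the minimax error $\tau\asymp\epsilon$ this is the conjectured $k^2/\epsilon^2$ barrier. There is no partition promise, no arithmetic condition on the parameters and no logarithmic loss. The algorithm in Proposition~\ref{prop:upper} needs only $O(\log d)$ times as many samples. Constant $\epsilon$ and larger errors follow from bipartite \pr{pc}, again without leakage (Theorem~\ref{thm:bip}).

\paragraph{Universality of the Robustness Gap.} The same barrier holds in every model with a first-order expansion whose score coordinates are uniformly square integrable martingale differences (Theorem~\ref{thm:univ}). Le Cam's differentiability in quadratic mean implies this for product models and for single-index regression. So the $k$-to-$k^2$ gap comes from sparsity and contamination, and has little to do with the distribution of the clean data.

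\paragraph{Techniques.} Earlier reductions arrange for each sample to depend on exactly one clique vertex, which is why they need a partition. We arrange for most samples to be built from a set of vertices that contains \emph{no} clique vertex. Also, a reduction to a robust problem need not be accurate in total variation. It may be off by $o(\epsilon^2n)$ in relative entropy. This removes the logarithmic losses. A similar tolerance for each sample gives universality.

\subsection{Related Work}

\paragraph{Robustness.} Statistical query lower bounds for robust sparse mean estimation were proved in \cite{DKS17}. The bound in \cite{BB19} is $\epsilon^3k^2$ samples for error about $\sqrt{\epsilon/\log n}$, with a tradeoff for smaller errors. The closest result to ours is the one in \cite{BB20}, which also treats robust sparse linear regression with Gaussian design and noise. Those results assume partite bipartite \pr{pc} and lose polylogarithmic factors. The universality theorems of \cite{BB19,BB20} concern uncorrupted sparse mixtures and require high-probability bounds on likelihood ratios.

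\paragraph{Average-case reductions.} Reductions from \pr{pc} to estimation problems were developed in \cite{BR13,MW15,BBH18}. Multiplying a Gaussian matrix by a contraction and then restoring its covariance is the \emph{dense Bernoulli rotation} of \cite{BB20}. It was applied there and in \cite{BJ23} within the parts of a partition, sometimes with random matrices. We borrow this step and change what it is applied to. Lemma~\ref{lem:gauss} is a variant of the kernels in \cite{MW15,BBH18}. Hirahara and Shimizu \cite{HS24} proved many formulations of \pr{pc} equivalent for cliques of size $N^{1/2-\Omega(1)}$. Our reduction is direct and uses none of these equivalences.

\subsection{Outline of the Paper}

Section~\ref{sec:form} states the problems and theorems. Section~\ref{sec:prelim} shows how errors of a reduction become corruptions. Section~\ref{sec:red} gives the reduction, Section~\ref{sec:rsme} applies it to mean estimation, and Section~\ref{sec:univ} proves universality. Section~\ref{sec:scope} lists what remains open.

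\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|\cdot\|_1$ for the total mass of a signed measure. The all-ones vector is $\one$, and $\one_S$ is the indicator of $S$. The standard normal density and distribution function are $\varphi$ and $\Phi$. Parameters are sequences, and they are known to all algorithms. As in \cite{BB19}, algorithms may evaluate explicit real expressions and sample Gaussians exactly.

\section{Problem Formulations and Main Lower Bounds}\label{sec:form}

\subsection{Adversaries and Detection Problems}

A law $Q$ on $n$-tuples is an \emph{$\epsilon$-corruption} of $P^{\otimes n}$ if $X\sim Q$ and $X^*\sim P^{\otimes n}$ can be coupled so that they always differ in at most $\epsilon n$ positions. Equivalently, a randomized adversary inspects a clean sample and replaces at most $\epsilon n$ points. In \emph{Huber's model}, the law must instead be $((1-\epsilon)P+\epsilon P_O)^{\otimes n}$ for some $P_O$.

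\begin{definition}[Detection Formulation]\label{def:det}
For a family $\{P_\theta\}_{\theta\in\bR^d}$, the robust detection problem with parameters $(n,k,d,\epsilon,\tau)$ is
\begin{align*}
H_0&:\ P_0^{\otimes n},\\
H_1&:\ \text{an $\epsilon$-corruption of }P_\theta^{\otimes n},\text{ where $\theta$ is $k$-sparse and }2\tau<\|\theta\|\le64\tau .
\end{align*}
When $P_\theta=\mN(\theta,I_d)$ we call it \pr{rsme}. A problem is \emph{hard} if, for every randomized polynomial time test, the Type I error plus the worst-case Type II error has limit inferior at least $1$.
\end{definition}

Suppose that an estimator satisfies $\|\hat\theta-\theta\|\le\tau$ with probability $2/3$, for every sparse $\theta$ and every adversary. Rejecting when $\|\hat\theta\|>\tau$ gives a test with total error at most $2/3$. So hardness of detection rules out efficient estimation with error $\tau$.

We call the parameters \emph{admissible} if
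\[
k\to\infty,\qquad k\le d\le k^{O(1)},\qquad 0<\epsilon\le\tfrac12,\qquad \frac{k\log d}{\tau^2}\le n\le k^{O(1)} .
\]
The lower bound on $n$ is the usual statistical scale for sparse estimation.

\subsection{Regular Models}

\begin{definition}[Regular Model]\label{def:reg}
For each $d$, let $\{P_\vartheta\}_{\vartheta\in\bR^d}$ be laws of an observation $Z=(Z_0,\dots,Z_d)$. The model is \emph{regular} if there are scores $s_j=s_j(Z_0,\dots,Z_j)$ for $1\le j\le d$, and functions $u,r$ not depending on $d$, such that:
\begin{enumerate}
\item[(R1)] Under $P_0$, we can sample $Z_j$ given $Z_{<j}$ and evaluate $s_j$ in polynomial time, and $\bE_0[s_j\mid Z_{<j}]=0$.
\item[(R2)] $\bE_0[s_j^2\,\one\{|s_j|>B\}]\le u(B)^2$ for all $j$, and $u(B)\to0$ as $B\to\infty$.
\item[(R3)] $\|P_\vartheta-(1+\la\vartheta,s\ra)P_0\|_1\le r(\|\vartheta\|)\,\|\vartheta\|$ whenever $\|\vartheta\|$ is below a fixed constant. Here $r$ is nondecreasing and $r(t)\to0$ as $t\to0$.
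\end{enumerate}
\end{definition}

A family $\{Q_t\}_{t\in\bR}$ with densities $q_t$ is \emph{differentiable in quadratic mean} at $0$, with score $s$, if $\|\sqrt{q_t}-\sqrt{q_0}-\frac t2s\sqrt{q_0}\|_{L^2}=o(t)$. In that case $\bE_0s=0$ and $\bE_0s^2<\infty$ \cite[Theorem 7.2]{vdV98}.

\begin{proposition}[Examples]\label{prop:ex}
Let $\{Q_t\}$ be differentiable in quadratic mean at $0$. Suppose that $Q_0$ can be sampled and $s$ evaluated efficiently. Then the following models are regular.
\begin{enumerate}
\item[(a)] The product model $Q_{\vartheta_1}\otimes\dots\otimes Q_{\vartheta_d}$.
\item[(b)] The regression model in which $X_1,\dots,X_d$ are i.i.d.\ from any fixed samplable law with mean $0$ and variance $1$, and $Y\mid X\sim Q_{\la\vartheta,X\ra}$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app}. Part (a) covers Bernoulli, Poisson, Laplace and Cauchy coordinates. Taking each $Z_j$ to be a pair, it also covers Ising and Gaussian graphical models supported on a matching. Part (b) covers logistic, probit and Poisson regression, and linear regression with any noise of finite Fisher information.

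\subsection{Main Average-Case Lower Bounds}

\begin{conjecture}[\pr{pc} Conjecture]\label{conj:pc}
If $K=o(\sqrt N)$, it is hard to distinguish $\mathcal G(N,1/2)$ from the same graph with a clique planted on $K$ uniformly random vertices.
\end{conjecture}

\begin{theorem}[Lower Bound for \pr{rsme}]\label{thm:main}
Assume the \pr{pc} conjecture. Let the parameters be admissible, with $d\ge k^2\epsilon/\tau^2$.
\begin{enumerate}
\item[(i)] If $\tau^2=o(\epsilon)$ and $n=o(k^2\epsilon^2/\tau^4)$, then \pr{rsme} is hard.
\item[(ii)] If $\tau^2\log d=o(\epsilon)$ and $n=o\big(k^2\epsilon^2/(\tau^4\log^2d)\big)$, then \pr{rsme} is hard with $H_1$ taken in Huber's model.
\end{enumerate}
\end{theorem}

The bound in (i) is optimal up to a factor $O(\log d)$ in the range of the next proposition. Its proof, in Appendix~\ref{app}, adapts the convex programs of \cite{Li17,BDLS17} and the recentering iteration of \cite{CDG19}.

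\begin{proposition}[Matching Algorithm]\label{prop:upper}
There are absolute constants $C,\epsilon_0>0$ with the following property. Suppose that $d\to\infty$, $\epsilon\le\epsilon_0$, $C\epsilon\sqrt{\log(1/\epsilon)}\le\tau\le1$ and
\[
n\ge C\left(\frac k{\tau^2}+\frac{k^2\epsilon^2}{\tau^4}\right)\log d .
\]
Then a polynomial time algorithm estimates every $k$-sparse Gaussian mean within $\tau$, under $\epsilon$-corruption, with probability $1-o(1)$.
\end{proposition}

The \emph{bipartite} \pr{pc} conjecture concerns a uniformly random $N\times d$ binary matrix, where $N$ and $d$ are polynomially related. It says that an all-ones $K\times k$ submatrix planted at a uniformly random location is hard to detect if $K=o(\sqrt N)$ and $k=o(\sqrt d)$. No partition is involved.

\begin{theorem}[Constant Corruption and Large Error]\label{thm:bip}
Assume the bipartite \pr{pc} conjecture. For admissible parameters with $d=\omega(k^2)$, $n=\omega(k)$ and $n=o(k^2\epsilon^2/\tau^4)$, \pr{rsme} is hard.
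\end{theorem}

The universality theorem allows a known linear map $V$ of the parameter. In regression this accounts for correlated covariates $V^\top X$.

\begin{theorem}[Universality]\label{thm:univ}
Assume the \pr{pc} conjecture. Let $\{P_\vartheta\}$ be regular and let $V\in\bR^{d\times d}$ satisfy $\|V\|\le1$. Let the parameters be admissible, with $d\ge k^2\epsilon/\tau^2$. Suppose that a sequence $B\ge1$ satisfies
\[
B^2\tau^2=o(\epsilon),\qquad \tau\big(u(B)+r(64\tau)\big)\le\frac{\epsilon}{200},\qquad n=o\!\left(\frac{k^2\epsilon^2}{B^4\tau^4}\right).
\]
Then robust detection is hard for the family $\{P_{V\theta}\}_{\theta\in\bR^d}$.
\end{theorem}

\begin{corollary}[The $k$-to-$k^2$ Gap in Every Regular Model]\label{cor:univ}
Assume the \pr{pc} conjecture, and fix a regular model and a constant $C\ge1$. Suppose that $k\to\infty$, $\epsilon\to0$, $k^2/\epsilon\le d\le k^{O(1)}$ and $k\log d/\epsilon^2\le n=o(k^2/\epsilon^2)$. Then no polynomial time estimator of a $k$-sparse parameter has error $C\epsilon$ with probability $2/3$ under $\epsilon$-corruption.
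\end{corollary}

\begin{proof}
Take $\tau=C\epsilon$ and a constant $B\ge1$ with $u(B)\le1/(400C)$. Since $r(64\tau)\to0$, Theorem~\ref{thm:univ} applies.
\end{proof}

For comparison, suppose that total variation is comparable to Euclidean distance on a bounded parameter set. Then a minimum distance estimator over a net \cite{Yat85} has error $O(\epsilon)$ with $O(k\log d/\epsilon^2)$ samples. For errors larger than $\epsilon$, suppose that $r(t)=O(t)$ and that the scores have exponential tails, as in Gaussian linear regression. Then Theorem~\ref{thm:univ} applies with $B=O(\log(2\tau/\epsilon))$.

\subsection{Overview of Techniques}

\paragraph{Sparse Centered Rotations.} View the input as a matrix with $N$ rows, about $K$ of which are shifted along an unknown sparse direction. Each output sample is a multiple of the average of all rows, minus the average of a small random set of rows. We choose the set so that it contains a clique row with probability less than $\epsilon$. Every sample whose set misses the clique has \emph{the same} mean, inherited from the overall average. These samples are the inliers. Sets that hit the clique, once or many times, give outliers, which may have any distribution. Centering keeps the operator norm of the map small, so the noise can be made exactly independent.

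\paragraph{Keeping Few Columns.} We use all $N$ rows, but only enough columns to contain about $k$ clique vertices. This separates the sparsity from the clique size, and gives the optimal dependence on $\epsilon$ and $\tau$ from a square instance.

\paragraph{Charging Errors to the Adversary.} Turning planted bits into shifted Gaussians costs logarithmic factors. We leave the planted entries non-Gaussian. The inliers see them only through one sum per column, so the resulting error in relative entropy is small. For universality, we likewise match the target model only to first order.

\section{Average-Case Reductions up to Corruption}\label{sec:prelim}

Suppose that a polynomial time map sends $H_0$ of one problem to $H_0$ of another. Suppose that it also sends every law in $H_1$ to within $o(1)$ total variation, uniformly, of a mixture of laws in the second $H_1$. Composing tests with the map shows that hardness of the first problem implies hardness of the second. The next two lemmas produce such mixtures.

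We use Marton's inequality \cite{Mar86}; see also \cite[Chapter 8]{BLM13}. For any law $Q$ on $m$-tuples, there is a coupling of $Q$ and $P^{\otimes m}$ in which the expected number of differing positions is at most $\sqrt{m\,\KL(Q,P^{\otimes m})/2}$.

\begin{lemma}[From Entropy to Corruption]\label{lem:marton}
Let $Q$ be a law on $n$-tuples and let $I\subseteq[n]$ satisfy $n-|I|\le\epsilon n/2$. If the marginal $Q_I$ satisfies $\KL(Q_I,P^{\otimes I})\le D$, then $Q$ is within total variation $\sqrt{2D/(\epsilon^2n)}$ of an $\epsilon$-corruption of $P^{\otimes n}$.
\end{lemma}

\begin{proof}
Couple $X_I\sim Q_I$ and $X_I^*\sim P^{\otimes I}$ by Marton's inequality. Extend $X_I$ to $X\sim Q$, and extend $X^*_I$ by fresh samples from $P$. By Markov's inequality, more than $\epsilon n/2$ positions of $I$ differ with probability at most $\sqrt{nD/2}\cdot2/(\epsilon n)$. On that event replace $X$ by $X^*$. The result is an $\epsilon$-corruption.
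\end{proof}

\begin{lemma}[Approximate Changes of Model]\label{lem:post}
Let $\Psi$ be a Markov kernel with $\TV(\Psi(P),P')\le\epsilon/4$. Apply $\Psi$ independently to each point of an $(\epsilon/2)$-corruption of $P^{\otimes n}$. The result is within total variation $e^{-\epsilon n/12}$ of an $\epsilon$-corruption of $(P')^{\otimes n}$.
\end{lemma}

\begin{proof}
Apply $\Psi$ to the clean and corrupted tuples using the same randomness. The outputs differ in at most $\epsilon n/2$ positions, and the clean outputs are i.i.d.\ from $\Psi(P)$. Couple each of these optimally with a draw from $P'$. The number of further differences is dominated by $\mathrm{Bin}(n,\epsilon/4)$, which exceeds $\epsilon n/2$ with probability at most $e^{-\epsilon n/12}$. On that event output the draws from $P'$ instead.
\end{proof}

\section{Reduction to Corrupted Gaussian Samples}\label{sec:red}

\subsection{Sparse Matrices and Gaussianization}

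The first lemma is \cite[Theorem 5.2]{LR15}, applied to the bipartite graph with biadjacency matrix $R$.

\begin{lemma}\label{lem:norm}
There is an absolute constant $C_0\ge1$ with the following property. Let $n\le N$ and $hN\ge\log(2N)$, and let $R\in\{0,1\}^{n\times N}$ have i.i.d.\ $\mathrm{Bern}(h)$ entries. Then $\|R-h\one\one^\top\|\le C_0\sqrt{hN}$ with probability at least $1-1/N$.
\end{lemma}

The second lemma is needed only for Huber's model.

\begin{lemma}\label{lem:gauss}
For $0<\gamma\le1/6$, there is an efficient kernel that maps a fair bit exactly to $\mN(0,1)$, and maps the bit $1$ to within total variation $e^{-1/(18\gamma^2)}$ of $\mN(\gamma,1)$.
\end{lemma}

\begin{proof}
Let $f_0(y)=\min\{e^{\gamma y-\gamma^2/2},3/2\}$ and $z=\int f_0\varphi$. For standard normal $g$,
\[
1-z\le\bP\big[\gamma g+\gamma^2/2>\log(3/2)\big]\le\bP[\gamma g>1/3]\le e^{-1/(18\gamma^2)}<\tfrac14 .
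\]
So $f=f_0/z$ lies in $[0,2]$. Map $1$ to the density $f\varphi$, and map $0$ to $(2-f)\varphi$. Both can be drawn by rejection from $\varphi$, and their average is $\varphi$. Both $f\varphi$ and the density of $\mN(\gamma,1)$ dominate $f_0\varphi$, so their distance is at most $1-z$.
\end{proof}

\subsection{The Sparse Centered Rotation}

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{0.94\textwidth}
\textbf{Algorithm} \pr{Sparse-Rotation}

\smallskip
\textit{Inputs}: a matrix $M\in\{0,1\}^{N\times d}$, integers $n,K\le N$, and $\epsilon\in(0,1/2]$. Put $h=\epsilon/(8K)$.
\begin{enumerate}
\item \textit{Gaussianize}: Set $Y_{uj}=(2M_{uj}-1)|g_{uj}|$ with independent $g_{uj}\sim\mN(0,1)$. In the \emph{Huber variant}, apply the kernel of Lemma~\ref{lem:gauss} to each entry instead.
\item \textit{Choose Rows}: Sample $R\in\{0,1\}^{n\times N}$ with i.i.d.\ $\mathrm{Bern}(h)$ entries and set
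\[
A=\frac{h\one\one^\top-R}{C_0\sqrt{hN}} .
\]
If $\|A\|>1$, output $n$ fresh samples from $\mN(0,I_d)$ and stop.
\item \textit{Rotate and Output}: Sample $W\in\bR^{n\times d}$ with i.i.d.\ $\mN(0,1)$ entries. Output the rows of
\[
X=AY+(I_n-AA^\top)^{1/2}\,W .
\]
\end{enumerate}
\end{minipage}}
\caption{Reduction from a planted all-ones submatrix to corrupted Gaussian samples.}\label{fig:red}
\end{figure}

The reduction is shown in Figure~\ref{fig:red}. It needs no information about the planted sets other than their approximate sizes.

\begin{theorem}[Guarantees of the Reduction]\label{thm:red}
Suppose that $hN\ge\log(2N)$. If $M$ is uniformly random, both variants output exactly $\mN(0,I_d)^{\otimes n}$.

Now fix $S\subseteq[N]$ and $T\subseteq[d]$ with $K/2\le|S|\le2K$ and $k/4\le|T|\le k$. Let $M$ equal $1$ on $S\times T$ and be uniformly random elsewhere. Put $\rho^2=\epsilon kK/(C_0^2N)$.
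\begin{enumerate}
\item[(a)] The output is within total variation
\[
N^{-1}+2ke^{-K/100}+e^{-\epsilon n/12}+\sqrt{k/n}
\]
of a mixture of $\epsilon$-corruptions of laws $\mN(\mu,I_d)^{\otimes n}$. Each $\mu$ is supported on $T$ and satisfies $\rho^2/512\le\|\mu\|^2\le\rho^2/2$.
\item[(b)] The output of the Huber variant is within total variation $N^{-1}+2Kk\,e^{-1/(18\gamma^2)}$ of $n$ samples from Huber's model around $\mN(\mu,I_d)$. Here $\mu$ is supported on $T$ and satisfies $\gamma^2\rho^2/512\le\|\mu\|^2\le\gamma^2\rho^2/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Step 1 maps fair bits to independent standard Gaussians. If $M$ is uniform, then given any $A$ with $\|A\|\le1$, the columns of $X$ are independent centered Gaussians with covariance $AA^\top+(I_n-AA^\top)=I_n$. This proves the first claim.

For the planted case, define
\[
I=\{i\in[n]:R_{iu}=0\text{ for all }u\in S\},\qquad a=\frac{h}{C_0\sqrt{hN}},\qquad\text{so that}\quad a^2=\frac{\epsilon}{8C_0^2KN}.
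\]
Then $A_{iu}=a$ for all $i\in I$ and $u\in S$. Each index lies outside $I$ independently, with probability at most $h|S|\le\epsilon/4$.

\emph{Proof of (a).} For $j\in T$, let $\Sigma_j=\sum_{u\in S}Y_{uj}=\sum_{u\in S}|g_{uj}|$. This is a $\sqrt{|S|}$-Lipschitz function of Gaussians, with mean $\sqrt{2/\pi}\,|S|$. Hence $|S|/2\le\Sigma_j\le|S|$ except with probability $2e^{-0.02|S|}\le2e^{-K/100}$. By Lemma~\ref{lem:norm} and a Chernoff bound, the event
\[
\|A\|\le1,\qquad n-|I|\le\epsilon n/2,\qquad K/4\le\Sigma_j\le2K\ \text{ for all }j\in T
\]
fails with probability at most $N^{-1}+e^{-\epsilon n/12}+2ke^{-K/100}$. It depends only on $R$ and the block $Y_{S\times T}$. Condition on values of these for which it holds.

Set $\mu_j=a\Sigma_j$ for $j\in T$, and $\mu_j=0$ otherwise. Then
\[
\frac{\rho^2}{512}=\frac k4\cdot\frac{a^2K^2}{16}\le\|\mu\|^2\le4ka^2K^2=\frac{\rho^2}2 .
\]

The remaining entries of $Y$ are still independent standard Gaussians, so the columns of $X$ are independent. A column $j\notin T$ has law $\mN(0,I_n)$. Let $A_S$ consist of the columns of $A$ indexed by $S$. A column $j\in T$ has law $\mN(A_SY_{S,j},\,I_n-A_SA_S^\top)$. Its restriction to $I$ therefore has law
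\[
\mN\big(\mu_j\one,\ I_{|I|}-a^2|S|\,\one\one^\top\big).
\]
This covariance differs from the identity in one eigenvalue, which equals $1-\delta$ with
\[
\delta=a^2|S||I|\le2a^2KN\le\epsilon/4 .
\]
The relative entropy of this column with respect to $\mN(\mu_j\one,I_{|I|})$ is $\frac12(-\delta-\log(1-\delta))\le\delta^2/2$. Summing over $j\in T$, the rows indexed by $I$ have relative entropy at most $k\epsilon^2/32$ with respect to $\mN(\mu,I_d)^{\otimes I}$. By Lemma~\ref{lem:marton}, the conditional law of $X$ is within $\sqrt{k/n}/4$ of an $\epsilon$-corruption of $\mN(\mu,I_d)^{\otimes n}$. Averaging over the conditioning proves (a).

\emph{Proof of (b).} At a cost of $|S||T|e^{-1/(18\gamma^2)}$ in total variation, we may take $Y$ to be $\gamma\one_S\one_T^\top$ plus a standard Gaussian matrix. Given $A$ with $\|A\|\le1$, the output then has the law of
\[
X'=\gamma(A\one_S)\one_T^\top+W',
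\]
where $W'$ is a standard Gaussian matrix independent of $A$. Define $X'$ by this formula for every $A$. This costs a further $1/N$.

The rows of $A$ are i.i.d., so the rows of $X'$ are i.i.d. With probability at least $1-\epsilon/4$ a row lies in $I$, and given this it has law $\mN(\mu,I_d)$ with $\mu=\gamma a|S|\one_T$. The law of a row is thus $(1-\epsilon)\mN(\mu,I_d)+\epsilon P_O$ for some $P_O$. Finally, $\|\mu\|^2=\gamma^2a^2|S|^2|T|$ lies between $\gamma^2\rho^2/128$ and $\gamma^2\rho^2/2$.
\end{proof}

\section{Lower Bounds for Robust Sparse Mean Estimation}\label{sec:rsme}

The proofs share a choice of parameters. Let
\[
\lambda=\frac{\tau^2}{\epsilon},\qquad C_1=2^{12}C_0^2,\qquad L=\left\lfloor\frac{k}{C_1\lambda}\right\rfloor ,
\]
and suppose that $n=o(k^2/\lambda^2)$. Then $n=o(L^2)$, so $L\to\infty$ and eventually $C_1\lambda\le k/L\le2C_1\lambda$. We will always take $N=KL$. Then $\rho^2=\epsilon k/(C_0^2L)$ lies in $[2^{12}\tau^2,2^{13}\tau^2]$. The means in Theorem~\ref{thm:red}(a) therefore satisfy
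\begin{equation}\label{eq:norm}
2\tau<\|\mu\|\le64\tau .
\end{equation}
Since $n\ge k\log d/\tau^2$, we also have
\begin{equation}\label{eq:dense}
hN=\frac{\epsilon L}8\ge\frac{k\epsilon^2}{16C_1\tau^2}\ge\frac{\log d}{16C_1}\cdot\frac{k^2/\lambda^2}{n}=\omega(\log d),\qquad \epsilon n\ge\frac{k\log d}{\lambda}\ge L\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part (i).} Set
\[
K=\max\{k,\lceil n/L\rceil\},\qquad N=KL,\qquad m=\lfloor kL/2\rfloor .
\]
Then $n\le N$ and $m\le N$. Also $m\le kL\le k^2/\lambda\le d$. Because $\lambda\to0$ and $n=o(L^2)$,
\[
\frac{K^2}N=\frac KL\le\max\left\{2C_1\lambda,\ \frac n{L^2}+\frac1L\right\}\to0 .
\]
So the \pr{pc} conjecture applies to graphs on $2N$ vertices with clique size $2K$. Moreover $k\le N\le L^2\le d^2$. All parameters are therefore polynomially bounded in $N$, and \eqref{eq:dense} gives $hN\ge\log(2N)$ eventually.

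Given such a graph, form the $N\times m$ biadjacency matrix between the first $N$ vertices and the next $m$ vertices. Append $d-m$ columns of fair bits to obtain $M$, and run \pr{Sparse-Rotation}.

If there is no clique, then $M$ is uniform and the output is $\mN(0,I_d)^{\otimes n}$. Otherwise, let $S$ and $T$ be the clique vertices among the rows and columns. Given these sets, $M$ has the law assumed in Theorem~\ref{thm:red}. Their sizes are hypergeometric, with means $K$ and $m/L\in[k/2-1,k/2]$ and with variances at most their means. By Chebyshev's inequality, the size conditions hold with probability $1-O(1/k)$.

Each error term in Theorem~\ref{thm:red}(a) tends to zero. Indeed $K\ge k\to\infty$, $\epsilon n\to\infty$, and $k/n\le\tau^2/\log d\to0$. By \eqref{eq:norm}, the output is within $o(1)$ of a mixture of laws in $H_1$. This proves (i).

\emph{Part (ii).} Put $\gamma=1/(6\sqrt{\log d})$. The parameters $(n,k,d,\epsilon,\tau/\gamma)$ satisfy the hypotheses of (i). Choose $L,K,N,m$ for these parameters and run the Huber variant. The factor $\gamma$ in Theorem~\ref{thm:red}(b) restores \eqref{eq:norm} for the original $\tau$. Since $Kk\le Lk\le d$, the error is at most $N^{-1}+2Kk/d^2=o(1)$.
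\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
Set $K=\lceil n/L\rceil$ and $N=KL$. Then $K^2/N\le n/L^2+1/L\to0$. We have $L\le n$ by \eqref{eq:dense}, so $n\le N\le2n$. Hence $N$ and $d$ are polynomially related and $hN\ge\log(2N)$ eventually. The bipartite conjecture applies to a $K\times k$ submatrix of an $N\times d$ matrix.

Run \pr{Sparse-Rotation} on this matrix. We have $K\ge n/L\ge C_1\log d/\epsilon$, so $ke^{-K/100}\to0$. The other error terms vanish by \eqref{eq:dense} and the assumption $n=\omega(k)$. Conclude using \eqref{eq:norm}.
\end{proof}

\section{Universality of the Robustness Gap}\label{sec:univ}

\subsection{Matching a Model to First Order}

Fix a regular model, a matrix $V$ with $\|V\|\le1$, and $B\ge1$. Let $\hat s_j$ be $s_j$ clipped to $[-B,B]$. The kernel $\Psi$ maps $x\in\bR^d$ to an observation $Z$ as follows.
\begin{enumerate}
\item Set $y=Vx+(I_d-VV^\top)^{1/2}w$ with $w\sim\mN(0,I_d)$, and let $\sigma_j=\operatorname{sign}(y_j)$.
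\item Sample $Z_0$ from its law under $P_0$.
\item For $j=1,\dots,d$, draw two independent candidates $z',z''$ from the law of $Z_j$ given $Z_{<j}$ under $P_0$. Set $Z_j=z'$ with probability
\[
\frac12+\sigma_j\,\frac{\hat s_j(Z_{<j},z')-\hat s_j(Z_{<j},z'')}{4B},
\]
and set $Z_j=z''$ otherwise.
\end{enumerate}
This takes polynomial time by (R1). It uses only the null law and its scores.

\begin{lemma}[First-Order Kernel]\label{lem:kernel}
We have $\Psi(\mN(0,I_d))=P_0$. If $\|\mu\|$ is below a fixed constant and $\theta=\mu/(\sqrt{2\pi}B)$, then
\[
\big\|\Psi(\mN(\mu,I_d))-P_{V\theta}\big\|_1\le3\|\mu\|^2+\big(u(B)+r(\|\theta\|)\big)\|\theta\| .
\]
\end{lemma}

\begin{proof}
Assume that $\|\mu\|\le1$. Put $\bar s_j=\hat s_j-\bE_0[\hat s_j\mid Z_{<j}]$ and $t_j=\bar s_j/(2B)\in[-1,1]$. By symmetry between the two candidates, the density of $Z_j$ given $Z_{<j}$ and $\sigma_j$ is $1+\sigma_jt_j$ relative to its null law.

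If $x\sim\mN(\mu,I_d)$, then $y\sim\mN(V\mu,I_d)$. So the $\sigma_j$ are independent, with means $m_j=2\Phi((V\mu)_j)-1$. The output therefore has density $\Lambda_d$ relative to $P_0$, where
\[
\Lambda_j=\prod_{i\le j}(1+m_it_i).
\]
For $\mu=0$ this equals $1$. In general, the bounds $|2\Phi(t)-1|\le|t|$ and $|2\Phi(t)-1-\sqrt{2/\pi}\,t|\le|t|^3$ give
\[
\|m\|\le\|\mu\|,\qquad\|m-2B\vartheta\|\le\|\mu\|^3,\qquad\text{where }\vartheta=V\theta .
\]

We compare $\Lambda_d$ with $1+\la\vartheta,s\ra$ in $L^2(P_0)$ in three steps. Each uses orthogonality of martingale differences. First,
\[
\Lambda_d-1-\sum_jm_jt_j=\sum_j(\Lambda_{j-1}-1)m_jt_j .
\]
Since $\bE_0\Lambda_j=1$ and $\bE_0\Lambda_j^2\le e^{\|m\|^2}$, the squared norm of this sum is at most $\|m\|^2(e^{\|m\|^2}-1)\le2\|\mu\|^4$.

Second, the sum $\sum_jm_jt_j-\sum_j\vartheta_j\bar s_j=\sum_j(m_j-2B\vartheta_j)t_j$ has norm at most $\|\mu\|^3$.

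Third, $s_j-\bar s_j$ is the conditionally centered version of $s_j-\hat s_j$. Its second moment is at most $u(B)^2$ by (R2). So $\sum_j\vartheta_j(s_j-\bar s_j)$ has norm at most $u(B)\|\theta\|$.

The $L^2$ norm bounds the $L^1$ norm. Adding the three bounds and applying (R3) finishes the proof.
\end{proof}

\subsection{Proof of the Universality Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $\tau'=\sqrt{2\pi}B\tau$. The parameters $(n,k,d,\epsilon/2,\tau')$ satisfy the hypotheses of Theorem~\ref{thm:main}(i), so \pr{rsme} is hard for them. Apply $\Psi$ to each sample of such an instance.

Under $H_0$ the result is $P_0^{\otimes n}$. Under $H_1$, the mean $\mu$ is $k$-sparse with $2\tau'<\|\mu\|\le64\tau'=o(1)$. So $\theta=\mu/(\sqrt{2\pi}B)$ is $k$-sparse with $2\tau<\|\theta\|\le64\tau$. By Lemma~\ref{lem:kernel}, eventually
\[
\TV\big(\Psi(\mN(\mu,I_d)),P_{V\theta}\big)\le O(B^2\tau^2)+32\tau\big(u(B)+r(64\tau)\big)\le o(\epsilon)+0.16\,\epsilon\le\epsilon/4 .
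\]
By Lemma~\ref{lem:post}, the output is within $e^{-\epsilon n/12}$ of an $\epsilon$-corruption of $P_{V\theta}^{\otimes n}$. This error tends to zero by \eqref{eq:dense}.
\end{proof}

\section{Scope and Open Problems}\label{sec:scope}

We have not shown that ordinary \pr{pc} implies partite \pr{pc}. Our reduction cannot control how many clique rows an outlier sees. It therefore does not produce the exact two-point mixtures that \cite{BB19} uses for uncorrupted sparse mixtures and for its semirandom theorem.

From ordinary \pr{pc} we need $\tau^2=o(\epsilon)$ and $d\ge k^2\epsilon/\tau^2$. Both restrictions come from using a square instance. We remove them only under the bipartite conjecture. A factor $\log d$ separates our lower bound from the algorithm, and Huber's model costs a further $\log^2d$. The universality theorem is proved for $\epsilon$-corruption only.

\appendix

\section{Deferred Proofs}\label{app}

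\begin{proof}[Proof of Proposition~\ref{prop:ex}]
In (a), let $Z_0$ be constant and $s_j=s(Z_j)$. In (b), let $Z_0=Y$, $Z_j=X_j$ and $s_j=s(Y)X_j$. In both cases the $Z_j$ are independent under $P_0$. The scores are conditionally centered and share one square integrable law. So (R1) and (R2) hold, and it remains to check (R3).

(a) Let $e=\sqrt{q_0}$. Write $\sqrt{q_{\vartheta_j}}=\alpha_je+v_j$ with $v_j\perp e$ and $\alpha_j=(1-\|v_j\|^2)^{1/2}$. Since $se\perp e$, differentiability gives
\[
\|v_j-\tfrac12\vartheta_jse\|\le\eta(\|\vartheta\|)\,|\vartheta_j|
\]
for some nondecreasing $\eta$ with $\eta(t)\to0$ as $t\to0$. In particular $\beta=\sum_j\|v_j\|^2=O(\|\vartheta\|^2)$.

Expand $\sqrt{p_\vartheta}=\bigotimes_j(\alpha_je+v_j)$ according to the set of positions that carry a $v_j$. Terms with different sets are orthogonal. Any product of the $\alpha_j$ lies in $[1-\beta,1]$. The terms with at least two $v_j$ have total squared norm at most $\sum_{i<j}\|v_i\|^2\|v_j\|^2\le\beta^2$. Hence, uniformly in $d$,
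\[
\Big\|\sqrt{p_\vartheta}-\big(1+\tfrac12\la\vartheta,s\ra\big)\sqrt{p_0}\Big\|_{L^2}\le\eta(\|\vartheta\|)\|\vartheta\|+O(\|\vartheta\|^2).
\]
Now square both functions and apply Cauchy--Schwarz. Since $\bE_0\la\vartheta,s\ra^2=O(\|\vartheta\|^2)$, this gives (R3).

(b) Let $\psi(t)=\|Q_t-(1+ts)Q_0\|_1$. By (a) with $d=1$, we have $\psi(t)=o(t)$ near $0$. Also $\psi(t)\le2+|t|\,\bE_0|s|$ for all $t$. So $\psi(t)\le\eta(|t|)|t|$ for some bounded nondecreasing $\eta$ that tends to $0$ at $0$.

Let $U=\la\vartheta,X\ra$. Then $\bE U^2=\|\vartheta\|^2$ and $\bP[|U|>\|\vartheta\|^{1/2}]\le\|\vartheta\|$. The left side of (R3) equals $\bE\psi(U)$, and by Cauchy--Schwarz
\[
\bE\psi(U)\le\|\vartheta\|\,\big(\bE\,\eta(|U|)^2\big)^{1/2}\le\|\vartheta\|\Big(\eta\big(\|\vartheta\|^{1/2}\big)+\|\vartheta\|^{1/2}\sup\eta\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
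By decreasing $\epsilon$, we may assume that $\epsilon n$ is an integer. Let $\mu+\xi_i$ be the clean samples and let $G$ be the set of uncorrupted indices. Put
\[
\alpha=\sqrt{\log d/n},\qquad\beta=\epsilon\log(1/\epsilon)+k\alpha^2,\qquad\delta=k\alpha+\beta,\qquad\eta=\sqrt k\,\alpha+\sqrt{\epsilon\beta}.
\]
Note that $\eta^2=O(\delta)$. Below, $v$ ranges over $2k$-sparse unit vectors. With probability $1-o(1)$, the following hold.
\begin{enumerate}
\item All entries of $\bar\xi=\frac1n\sum_i\xi_i$ and of $\frac1n\sum_i\xi_i\xi_i^\top-I_d$ are $O(\alpha)$.
\item $\frac1n\sum_{i\in J}\la v,\xi_i\ra^2=O(\beta)$ for all $v$ and all $J$ with $|J|\le2\epsilon n$.
\item The coordinatewise median of the corrupted sample is within $O(\sqrt d)$ of $\mu$.
\end{enumerate}
The first and third follow from Bernstein's inequality and a union bound. The second follows from the tail bound for the norm of a Gaussian $|J|\times2k$ matrix, with a union bound over $J$ and the support of $v$.

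Given a current estimate $\nu$, solve the semidefinite program
\[
\min_{w}\ \max_{U}\ \sum_iw_i\,(X_i-\nu)^\top U(X_i-\nu).
\]
Here $w$ is a probability vector with $w_i\le1/((1-\epsilon)n)$, and $U\succeq0$ satisfies $\operatorname{tr}U=1$ and $\sum_{a,b}|U_{ab}|\le2k$. Let $\mu_w=\sum_iw_iX_i$. The next estimate $\nu'$ keeps the $k$ largest entries of $\mu_w$ in absolute value.

Write $\Delta=\mu-\nu$ and $\varrho=\|\Delta\|$. Uniform weights on $G$ are feasible. By item 1 and the bound $2\bar\xi^\top U\Delta\le\bar\xi^\top U\bar\xi+\varrho^2$, the optimal value is at most $1+O(\delta+\varrho^2)$.

For the optimal $w$, set $y_i=1-(1-\epsilon)n\,w_i\one\{i\in G\}$. Then $y_i\in[0,1]$ and $\sum_iy_i\le2\epsilon n$. So $y$ is a convex combination of indicators of sets of size at most $2\epsilon n$. Items 1 and 2 and Cauchy--Schwarz now give
\[
\sum_{i\in G}w_i\la v,\xi_i\ra^2\ge1-O(\delta),\qquad\Big|\sum_{i\in G}w_i\la v,\xi_i\ra\Big|=O(\eta).
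\]
Therefore $\sum_{i\in G}w_i\la v,X_i-\nu\ra^2\ge1-O(\delta+\varrho^2)$. Since $U=vv^\top$ is feasible, it follows that
\[
\sum_{i\notin G}w_i\la v,X_i-\nu\ra^2=O(\delta+\varrho^2).
\]
The total weight outside $G$ is at most $2\epsilon$. By Cauchy--Schwarz,
\[
|\la v,\mu_w-\mu\ra|\le O(\eta)+O\big(\sqrt{\epsilon(\delta+\varrho^2)}\big)+2\epsilon\varrho .
\]

On the union of the supports of $\nu'$ and $\mu$, the vector $\nu'$ is at least as close to $\mu_w$ as $\mu$ is. So $\|\nu'-\mu\|\le2\sup_v|\la v,\mu_w-\mu\ra|$. For small $\epsilon_0$ this gives
\[
\|\nu'-\mu\|\le O\big(\eta+\sqrt{\epsilon\delta}\big)+\varrho/2 .
\]
Start from the median and iterate $O(\log(nd))$ times. The final error is
\[
O\left(\sqrt{\frac{k\log d}n}+\epsilon\sqrt{\log(1/\epsilon)}+\sqrt\epsilon\Big(\frac{k^2\log d}n\Big)^{1/4}\right),
\]
which is at most $\tau$ when $C$ is large.
\end{proof}

\begin{thebibliography}{BDLS17}

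\bibitem[BB19]{BB19} M. Brennan and G. Bresler. Average-case lower bounds for learning sparse mixtures, robust estimation and semirandom adversaries. arXiv:1908.06130, 2019.

\bibitem[BB20]{BB20} M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020. arXiv:2005.08099.

\bibitem[BBH18]{BBH18} M. Brennan, G. Bresler and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018.

\bibitem[BDLS17]{BDLS17} S. Balakrishnan, S. Du, J. Li and A. Singh. Computationally efficient robust sparse estimation in high dimensions. \emph{COLT}, 2017.

\bibitem[BJ23]{BJ23} G. Bresler and T. Jiang. Detection-recovery and detection-refutation gaps via reductions from planted clique. \emph{COLT}, 2023.

\bibitem[BLM13]{BLM13} S. Boucheron, G. Lugosi and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

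\bibitem[BR13]{BR13} Q. Berthet and P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.

\bibitem[CDG19]{CDG19} Y. Cheng, I. Diakonikolas and R. Ge. High-dimensional robust mean estimation in nearly-linear time. \emph{SODA}, 2019.

\bibitem[DKS17]{DKS17} I. Diakonikolas, D. Kane and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.

\bibitem[HS24]{HS24} S. Hirahara and N. Shimizu. Planted clique conjectures are equivalent. \emph{STOC}, 2024.

\bibitem[Li17]{Li17} J. Li. Robust sparse estimation tasks in high dimensions. arXiv preprint, 2017.

\bibitem[LR15]{LR15} J. Lei and A. Rinaldo. Consistency of spectral clustering in stochastic block models. \emph{Annals of Statistics}, 43(1), 2015.

\bibitem[Mar86]{Mar86} K. Marton. A simple proof of the blowing-up lemma. \emph{IEEE Transactions on Information Theory}, 32(3), 1986.

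\bibitem[MW15]{MW15} Z. Ma and Y. Wu. Computational barriers in minimax submatrix detection. \emph{Annals of Statistics}, 43(3), 2015.

\bibitem[vdV98]{vdV98} A. van der Vaart. \emph{Asymptotic Statistics}. Cambridge University Press, 1998.

\bibitem[Yat85]{Yat85} Y. Yatracos. Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \emph{Annals of Statistics}, 13(2), 1985.

\end{thebibliography}

\end{document}
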